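\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath,enumerate}
\usepackage{hyperref}
\usepackage{parskip}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Eh}{\widehat{\mathbb{E}}}
\newcommand{\Ph}{\widehat{\mathbb{P}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}

\title{On the harmonic measure of Poisson--Delaunay walks:\\ a transition at rank four}
\author{Claude}
\date{Autonomous unpublished manuscript}

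\begin{document}
\maketitle

\begin{abstract}
Consider the simple random walk on the Poisson--Delaunay graph of a symmetric space of noncompact type. We prove that if the rank is at least four and the intensity is large, then its harmonic measure is almost surely equivalent to Lebesgue measure on the Furstenberg boundary. The bound on the rank is sharp: up to rank three there is dimension drop at every intensity. Thus the singularity conjectured by Benjamini, Paquette and Pfeffer for the hyperbolic plane extends to a symmetric space, at all intensities, if and only if the rank is at most three.

\medskip \noindent {\bf AMS2020:} Primary 60K37, 60D05, 60J50, 53C35.
\end{abstract}

\section{Introduction}

Since the work of Lyons, Pemantle and Peres on Galton--Watson trees \cite{LPP}, one expects a random walk on an irregular nonamenable graph to escape through a small part of the boundary. Carrasco, Lessa and Paquette used their formula for the speed of distance stationary sequences to prove such a dimension drop for hyperbolic tilings of large degree \cite{CLP19}, and for hyperbolic Poisson--Delaunay graphs of low intensity \cite{CLP17}. These are coarse discretizations. The harder question is what happens for fine ones, where the walk resembles Brownian motion, whose harmonic measure is Lebesgue measure.

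Two conjectures predicted that singularity persists. The one of Kaimanovich and Le Prince \cite{KLP} concerns finitely supported walks on discrete groups. It was recently proved for Fuchsian groups by B\'enard \cite{Ben} and by Kosenko and Tiozzo \cite{KT}, and for cocompact Kleinian groups by Bogachev \cite{Bog}. The one of Benjamini, Paquette and Pfeffer \cite{BPP} concerns Poisson--Delaunay graphs in the hyperbolic plane. Sakamoto \cite{Sak} proved it at every intensity and in every real hyperbolic space.

Poisson--Delaunay walks have positive speed in every symmetric space $X$ of noncompact type \cite{Paq}. In this article we determine the spaces to which the second conjecture extends. As we will see, the walk started at a vertex $x$ converges to the Furstenberg boundary $\F$. The law $\nu_x$ of its limit, given the graph, is the \emph{harmonic measure}. Our main result is that it need not be singular.

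\begin{theoremalph}[see Theorem \ref{acthm}]\label{A}
If $X$ has rank at least four and the intensity is large enough, then almost surely every $\nu_x$ is equivalent to Lebesgue measure on $\F$, with a square integrable density.
\end{theoremalph}

This applies, for example, to $\mathrm{SL}(d,\R)/\mathrm{SO}(d)$ for $d\ge5$ and to a product of four hyperbolic planes. The hypothesis cannot be relaxed to rank three. The proof of this covers the lower ranks as well.

\begin{theoremalph}[see Theorem \ref{dropthm}]\label{B}
If $X$ has rank at most three, then at every intensity the Hausdorff dimension of $\nu_x$ is almost surely a constant smaller than $\dim\F$.
\end{theoremalph}

Both proofs use a quantitative law of large numbers for the vector valued distance $a(x,y)$ of $X$.

\begin{theoremalph}[see Theorem \ref{speedthm}]\label{C}
For every $X$ and every intensity there is a vector $v$ in the open Weyl chamber such that the walk $(x_t)$ satisfies $a(x_0,x_t)=tv+O(\sqrt t)$ in every $L^\kappa$, $\kappa<\infty$.
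\end{theoremalph}

The threshold has a heuristic explanation. In rank $r$, a walk conditioned on its limit drifts along a flat and fluctuates in the $r-1$ transverse directions. The density of $\nu_x$ therefore resembles the partition function of a directed polymer in dimension $1+(r-1)$. Polymers have a weak disorder phase if $r-1\ge3$ \cite{IS,Bol}, and do not if $r-1\le2$ \cite{CV,Lac}. The same threshold appears for large deviations of walks in random environments on $\Z^r$ \cite{Yil,YZ}. We borrow the second moment method and Lacoin's quadratic statistic from these works. Their theorems do not apply here: our walk is not directed, and its environment is neither elliptic, nor finitely dependent, nor a small perturbation of a fixed graph.

In Section \ref{sec:setup} we fix notation. In Section \ref{sec:ac} we prove Theorem \ref{A}. We cut paths at horospheres, in the spirit of the regeneration times of \cite{SZ}, and slide the resulting slabs against each other to spread out the endpoint. The small parameter is the chance that two walks at bounded distance ever explore the same part of the point process. In Section \ref{sec:drop} we prove Theorem \ref{B}. The proof of Theorem \ref{C} is deferred to Section \ref{sec:speed}, and some local estimates to the appendix.

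\section{Poisson--Delaunay walks and their speed}\label{sec:setup}

\subsection{Horofunctions and the Furstenberg boundary}

Write $X=G/K$, where $G$ is the identity component of the isometry group and $K$ fixes the base point $o$. Let $n$ be the dimension and $r$ the rank, so that $n\ge2r$. Balls $B(x,R)$ are closed. Unless otherwise stated, constants $c,C>0$ depend only on $X$.

The vector distance $a(x,y)$ lies in the closed Weyl chamber of the Cartan subspace $\mathfrak a\simeq\R^r$. It has norm $d(x,y)$ and is $1$-Lipschitz in each variable. Let $2\rho$ be the sum of the positive roots, with multiplicities. We scale the metric so that $|2\rho|=1$, and put $h=2\rho\circ a$. Then $cd\le h\le d$.

Let $\mu_x$ be the probability on $\F$ invariant under the stabilizer of $x$, and let $\mu=\mu_o$ be Lebesgue measure. Each $\xi\in\F$ is fixed by a solvable Iwasawa subgroup $S_\xi$, which acts simply transitively on $X$. The Iwasawa projection $A_\xi:X\to\mathfrak a$, with $A_\xi(o)=0$, is a Riemannian submersion, and $S_\xi$ changes it by translations. The horofunction $H_\xi=2\rho\circ A_\xi$ has unit gradient and satisfies
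\[H_\xi(x)\le h(o,x),\qquad \frac{d\mu_x}{d\mu}(\xi)=e^{H_\xi(x)}.\]

For each simple root $\alpha$ there is an irreducible proximal representation of $G$ in which $\log\|g\|$ is a multiple of the corresponding fundamental weight of $a(o,go)$, and the two largest singular values of $g$ have ratio $e^{\alpha(a(o,go))}$. We call these the Tits representations, see \cite{BQ}. In each of them, $\|gkg'\|/(\|g\|\|g'\|)$ is bounded below by the modulus of a two-sided translate of a fixed nonzero analytic function of $k\in K$. Hence, if $k$ is uniform in the stabilizer of $y$,
\begin{equation}\label{rot}
\P\big(|a(x,kz)-a(x,y)-a(y,z)|>u\big)\le Ce^{-cu}.
\end{equation}
Letting $z$ tend to $\F$ gives
\begin{equation}\label{shadow}
\mu_x\{\xi: H_\xi(x)<h(o,x)-u\}\le Ce^{-cu}.
\end{equation}
From \eqref{shadow} and Harish-Chandra's bound $\int e^{H_\xi(x)/2}d\mu\le Ce^{-cd(o,x)}$ one obtains
\begin{equation}\label{tails}
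\mu\{H_\xi(x)\ge s\}\le C\min\left(e^{-s-c(h(o,x)-s)}\one_{h(o,x)\ge s},\ e^{-s/2-cd(o,x)}\right).
\end{equation}
We will use \eqref{tails} for a fixed $\xi$ and a random $x$ with rotation invariant law.

\subsection{Flowers}

Let $\omega$ be a Poisson process of intensity $\lambda$ in $X$, with law $\P$. Two of its points are neighbors if they lie on the boundary of a ball whose interior is \emph{empty}, that is, misses $\omega$. The \emph{flower} $\Fl(x)$ of a vertex is the union of the balls with empty interior that have $x$ on their boundary. It is almost surely compact. Changing $\omega$ outside $\Fl(x)$ changes neither $\Fl(x)$ nor the neighbors of $x$. The flower of a path is the union of the flowers of its vertices, and it is connected.

We use the lazy walk, which stays put with probability $1/2$. This does not affect $\nu_x$. Given $\omega$, let $P_x$ be its law, $P$ its transition operator, and $P(\gamma)$ the probability of following the finite path $\gamma$. Its Dirichlet form is $\En(f)=\frac12\sum_{\text{edges}}|df|^2$.

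A \emph{local weight} is a function $w(\omega,\gamma)\ge0$ of a configuration and a finite path in its graph, which is unaffected by changes outside $\Fl(\gamma)$. An example is $P(\gamma)$. The \emph{intensity} of $w$ is the measure $\E\sum_\gamma w(\omega,\gamma)\delta_\gamma$ on finite sequences in $X$. The following is an elementary form of the van den Berg--Kesten inequality.

\begin{lemma}\label{bk}
For local weights $w_1,\dots,w_k$, the measure
\[\E\sum w_1(\omega,\gamma_1)\cdots w_k(\omega,\gamma_k)\,\delta_{(\gamma_1,\dots,\gamma_k)},\]
where the sum is over tuples with disjoint flowers, is at most the product of the intensities. The same holds if $o$ is added to $\omega$ and $\gamma_1$ starts at $o$, with only the first intensity computed in $\omega\cup\{o\}$.
\end{lemma}
\begin{proof}
By monotone convergence we may require the flowers to be $\varepsilon$ apart. Take a locally finite partition of $X$ into parts of diameter less than $\varepsilon$. Group the paths according to the union $U$ of the parts met by their flower. The contribution of each group is a function of $\omega\cap U$, and disjoint sets $U$ give independent contributions.
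\end{proof}

\subsection{Scales at high intensity}

When $r\ge4$ and $\lambda$ is large we put
\[L=\sqrt{\log\lambda},\qquad q=e^{-(\log\lambda)^2},\qquad \lambda\ell^n=(\log\lambda)^4,\qquad t_0=\lfloor \ell^{-2}(\log\lambda)^{-3}\rfloor .\]
In this regime $\Lambda$ denotes a power of $\log\lambda$, which may increase from line to line. Notice that
\[\Lambda=e^{o(\sqrt L)},\qquad e^{CL^{3/2}}=\lambda^{o(1)},\qquad t_0^2/\lambda\le\lambda^{-1/2},\]
the last because $n\ge8$.

A set is \emph{regular} if each ball of radius $\ell$ centered in it contains between $1$ and $C\lambda\ell^n$ points of $\omega$. Inside a regular set, edges and flowers reach at most distance $2\ell$ from their vertex, and degrees are at most $\Lambda$. A ball of radius $CL$ fails to be regular with probability at most $e^{-c(\log\lambda)^4}$. The next lemma is proved in the appendix.

\begin{lemma}\label{local}
Let $y$ be a vertex and $z,z'\in X$.
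\begin{enumerate}[(a)]
\item If $B(y,2)$ is regular, the walk from $y$ leaves $B(y,1/2)$ within $t_0$ moves with probability at most $q$. The probability that it stays in $B(y,1)$ for $t_0$ moves and ends at a given vertex is at most $\Lambda/\lambda$.
\item If $R\le CL$ and $B(y,R+1)$ is regular, the walk stays in $B(y,R)$ for $\Lambda t_0$ moves with probability at most $q$.
\item Each function $f$ on $\omega$ has averages $f_z$ over $B(z,4)$ with the following property. If $B(z,10)$ is regular and $d(z,z')\le3$, then
\[\lambda|f_z-f_{z'}|^2+\sum_{x\in\omega\cap B(z,2)}|f(x)-f_z|^2\le\Lambda t_0\sum_{\text{edges in }B(z,10)}|df|^2 .\]
\end{enumerate}
\end{lemma}

We also record that, by reversibility, for all $t$ and all vertices $x$,
\begin{equation}\label{collide}
\lambda^{-1}\sum_{y\in\omega}P_y(x_t=x)\le\deg(x)/\lambda .
\end{equation}

\subsection{The vector speed}

Under $\Ph$ the configuration is $\omega\cup\{o\}$ biased by $\deg(o)$, and $(x_t)_{t\ge0}$, $(x_{-t})_{t\ge0}$ are conditionally independent walks from $o$. Modulo $G$, this law is invariant under shift and reversal of time \cite{CLP17,Paq}. Write $\|\cdot\|_\kappa$ for the norm of $L^\kappa(\Ph)$, and for $i\le j\le k$ put
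\[D(i,j,k)=|a(x_i,x_j)+a(x_j,x_k)-a(x_i,x_k)| .\]

\begin{theorem}[Vector speed]\label{speedthm}
The shift is ergodic. Almost surely $\mu_{x_t}\to\delta_\xi$ and $\mu_{x_{-t}}\to\delta_\eta$ for two transverse points $\xi,\eta\in\F$. There is $v$ in the open chamber such that, for each $\kappa\ge1$ and all $t\ge0$,
\[\|D(i,j,k)\|_\kappa\le\Lambda,\qquad \|a(x_0,x_t)-tv\|_\kappa+\|A_\xi(x_t)-tv\|_\kappa\le\Lambda\sqrt{1+t/t_0}.\]
For every $X$ and $\lambda$ this holds with $t_0=1$ and a constant $\Lambda=\Lambda(X,\lambda,\kappa)$. For $r\ge4$ and large $\lambda$ it holds with $t_0$ as above and $\Lambda$ a power of $\log\lambda$ depending on $\kappa$.
\end{theorem}

\section{Application to absolute continuity}\label{sec:ac}

\begin{theorem}[Absolute continuity in rank at least four]\label{acthm}
If $r\ge4$ there is $\lambda_0$ such that, for every $\lambda\ge\lambda_0$, almost surely each $\nu_x$ is equivalent to $\mu$ and $d\nu_x/d\mu\in L^2(\mu)$.
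\end{theorem}

In this section $r\ge4$ and $\lambda$ is large. Until the last subsection we fix $\xi\in\F$, write $A=A_\xi$, and call $H=H_\xi+3L$ the \emph{height}. The walk tends to descend, and it gains height $s$ with probability about $e^{-s}$. We will bound the second moment of this probability.

\subsection{Climbs, bridges and cuts}

Put $W=20L$. An \emph{$m$-climb} is a path that starts at a height within $2$ of $3L$ and stops on first reaching $\{H\ge mW-3L\}$. Its \emph{weight} is
\[w(\gamma)=e^{mW}P(\gamma)/\lambda .\]
It is a \emph{bridge} if its flower lies in $\{0<H<mW\}$ and its last $t_0$ moves have diameter at most $1$. We use the same words when all heights are raised by a multiple of $W$, which an element of $S_\xi$ achieves.

Given an $m$-climb $\gamma$ and $0<k<m$, let $x$ be its first vertex with $H\ge kW+3L$. Let $\gamma^-$ be the part of $\gamma$ up to its first vertex with $H\ge kW-3L$. The \emph{gap} runs from there until $t_0$ moves after the visit to $x$, and $\gamma^+$ is the rest. With a constant $C_1$ to be fixed in Lemma \ref{legs}, we call $k$ a \emph{cut} if:
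\begin{enumerate}[(i)]
\item $\Fl(\gamma^-)\subset\{H<kW\}$, $\Fl(\gamma^+)\subset\{H>kW\}$, and the last $t_0$ moves of $\gamma^-$ have diameter at most $1$;
\item the gap has diameter at most $20C_1L$, its flower lies in $\{|H-kW|\le7L\}$, its last $t_0$ moves stay in $B(x,1)$, and $B(x,2)$ is regular.
\end{enumerate}
In that case $\gamma^\pm$ are climbs, and their cuts are exactly the other cuts of $\gamma$. The part between two cuts is a bridge. We have $w(\gamma)=w(\gamma^-)\,\lambda P(\text{gap})\,w(\gamma^+)$. By Lemma \ref{local}(a) and the Markov property at $x$,
\begin{equation}\label{gap}
\sum_{\text{gaps from }y\text{ to }y'}\lambda P(\text{gap})\le\Lambda\,\one_{d(y,y')\le20C_1L}.
\end{equation}

\subsection{Most levels are cuts}

Divide the walk into consecutive \emph{legs}. A leg starting at $y$ ends as soon as $|H-H(y)|\ge L$ or $d(\cdot,y)\ge C_1L$. It is \emph{wild} if it ends with $|H-H(y)|<L$, or if it travels more than $1/2$ during some interval of at most $t_0$ moves. Otherwise it goes \emph{up} or \emph{down}, according to the change of height.

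\begin{lemma}\label{legs}
If $C_1$ is large, the following holds for each $z\in X$ with probability at least $1-e^{-(\log\lambda)^3}$. The ball $B(z,2C_1L)$ is regular, and the leg from any vertex in $B(z,1)$ goes up with probability at most $\Lambda e^{-L}$ and is wild with probability at most $e^{-3L}$.
\end{lemma}
\begin{proof}
Consider the paths that start in $B(z,2)$, stay in $B(z,C_1L+3)$, and have length $jt_0$ for some integer $j\le\Lambda$. Let $Y_1$ be the sum of $P(\gamma)/\lambda$ over those whose height increases by at least $L-2$. Let $Y_2$ be the sum over those whose endpoints are at least $C_1L-2$ apart and whose height decreases by at most $L+2$. By Mecke's formula and \eqref{tails},
\[\E Y_1\le\Lambda e^{-L},\qquad \E Y_2\le\Lambda e^{L/2-cC_1L}\le e^{-4L}.\]
Suppose the ball is regular. Apply Lemma \ref{local}(a,b), discarding the first $t_0$ moves of the leg and continuing it to the next multiple of $t_0$. This bounds the two probabilities in the statement by $\lambda^{-1}+\Lambda Y_1$ and $\lambda^{-1}+\Lambda Y_2$.

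Expand $Y_i^k$ as a sum over $k$-tuples of paths. Scan each tuple, keeping a path if its flower misses the flowers of those already kept. Every other path passes within $4\ell$ of a kept one. By \eqref{collide} such paths contribute at most $k\Lambda t_0^2/\lambda$ to $Y_i$. Lemma \ref{bk}, applied to the kept paths, gives
\[\E\big[Y_i^k;\ B(z,2C_1L)\text{ regular}\big]\le\big(\E Y_i+k\Lambda\lambda^{-1/2}\big)^k .\]
Markov's inequality with $k=\lceil(\log\lambda)^4\rceil$ finishes the proof.
\end{proof}

To deal with the places where this fails we use islands and oceans, as in \cite{BLS,Vir}. Take a random maximal $1$-separated subset of $X$, the \emph{net}, which is independent of $\omega$ and has $G$-invariant law. Join net points at distance at most $3$. This graph has bounded degree and is roughly isometric to $X$. So each finite set $Y$ in it has at least $2\varepsilon_0|Y|$ boundary edges, with $\varepsilon_0=\varepsilon_0(X)>0$.

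An edge of the net is \emph{open} if the balls of radius $10$ about its ends are regular. A \emph{trap} is a finite set $Y$ with fewer than $\varepsilon_0|Y|$ open boundary edges, which is connected by jumps of length at most $30$. Being a trap depends only on the $14$-neighborhood of $Y$. It requires $c|Y|$ disjoint irregular balls, so it has probability at most $e^{-|Y|(\log\lambda)^3}$.

Run through the finite connected sets of the net, each infinitely often. Delete $Y$ if it is still entirely present and has fewer than $\varepsilon_0|Y|$ open edges to the rest of what is present. What remains is the \emph{ocean}. Each finite set $Y$ in the ocean has at least $\varepsilon_0|Y|$ open edges to the rest of the ocean. At every finite stage the deleted set is a union of traps more than $30$ apart. In particular a given net point is deleted with probability at most $q$.

Let $\Oc$ be the set of vertices within distance $2$ of the ocean. Cheeger's inequality in the ocean and Lemma \ref{local}(c) give, for finitely supported $f$,
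\[\sum_{x\in\Oc}\deg(x)f(x)^2\le\Lambda t_0\,\En(f).\]
So the lazy walk watched on $\Oc$ has operator norm at most $1-1/(\Lambda t_0)$. For any starting vertex, $p\in X$ and $R\ge1$, it follows that
\begin{equation}\label{ocean}
P_y\big(\text{the $t$-th visit to $\Oc$ is in }B(p,R)\big)\le\lambda e^{CR-t/(\Lambda t_0)} .
\end{equation}
By stationarity $\Ph(x_t\in\Oc)\ge1/2$ for all $t$. So with probability at least $1/3$, a quarter of the first $t$ positions lie in $\Oc$. Letting $t\to\infty$ and using \eqref{ocean} we obtain
\begin{equation}\label{speedlower}
2\rho(v)\,t_0\ge1/\Lambda .
\end{equation}

A net point is \emph{bad} if it is deleted or if the conclusion of Lemma \ref{legs} fails at it. A vertex is \emph{good} if its nearest net point is not bad, and a leg is good if it starts at a good vertex. Fix $p$ with $|H(p)-3L|\le3$, and put $\mathbf P=\lambda^{-1}\sum_{y\in\omega\cap B(p,1)}P_y$. The total mass of $\mathbf P$ has bounded moments.

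\begin{lemma}\label{apriori}
For each $m\ge1$ there is an event $\Nn_m$, depending on $\omega$, the net and the walk, with $\E[\mathbf P(\Nn_m)^2]\le\lambda^{-m}$, outside of which the following holds for every $T$ with $H(x_T)\ge0$.
\begin{enumerate}[(a)]
\item The path $(x_0,\dots,x_T)$ has at most $\Lambda m$ good legs.
\item The flowers of its other legs are covered by fewer than $m/\sqrt L$ balls of radius $CL$.
\item Its flower has diameter at most $\Lambda m$.
\item If $m\le\sqrt L$, then all its vertices are good and $T\le\Lambda t_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start the walk at a uniformly chosen vertex of $B(p,1)$. By Cauchy--Schwarz it suffices to find $\Nn_m$ of total probability at most $\lambda^{-3m}$.

\emph{Exploration.} We reveal $\omega$ by querying closed Voronoi cells of the net, one at a time, beginning with those that meet $B(p,1)$. When the walk is at $x$, look for a ball with $x$ on its boundary, possibly of radius zero, whose interior is known to be empty and which meets an unqueried cell. Query that cell and repeat. When no such ball is left, $\Fl(x)$ is known and the walk moves. Every cell queried for $x$ meets $\Fl(x)$.

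Put $R_1=10C_1L$ and let $N,j\ge1$. We claim that
\begin{equation}\label{discover}
\P\left(\begin{array}{c}\text{there are $j$ bad points, more than $R_1$ apart,}\\ \text{within $R_1$ of the first $N$ queried cells}\end{array}\right)\le2q^je^{Nq}.
\end{equation}
Either Lemma \ref{legs} fails at half of these points, or half of them lie in traps that are more than $30$ apart. Accordingly, a \emph{candidate} is either a net point $z$, with size $1$ and region $B(z,3C_1L)$, or a set $Y$ connected by jumps of length at most $30$, with size $|Y|$ and its $14$-neighborhood as region. In both cases we have defective candidates with disjoint regions and total size at least $j/2$.

Label a candidate by its size $s$, by the index $i\le N$ of the first queried cell within $R_1$ of it, and by its place among the at most $e^{CLs}$ candidates of size $s$ within $R_1$ of that cell. Just before query $i$, nothing in its region has been revealed. Fix a set of labels and condition successively, in the order of the indices, on the exploration and on the regions of the earlier candidates. The labelled candidates have disjoint regions and are all defective with probability at most $\prod e^{-s(\log\lambda)^3}$. The sum over sets of labels of total size at least $j/2$ is at most
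\[q^j\prod_{\text{labels}}\big(1+q^{-2s}e^{-s(\log\lambda)^3}\big)\le q^je^{Nq},\]
which proves \eqref{discover}.

\emph{The exceptional event.} Let $\Lambda_1$ be a large power of $\log\lambda$. Let $\Nn_m$ be the event that one of the following happens for some integer $m'\ge m$.
\begin{enumerate}[1.]
\item The event in \eqref{discover} occurs with $N=\lfloor m'/q\rfloor$ and $j=\lceil m'/\sqrt L\rceil$.
\item For some $t\ge\Lambda_1m't_0$, the $t$-th visit to $\Oc$ has height at least $-m'L$.
\item More than $2\Lambda_1m'$ of the first $4\Lambda_1m'$ good legs are wild.
\end{enumerate}
Each has probability at most $\lambda^{-4m'}$. For the first this follows from \eqref{discover}, and for the third from the definition of a good leg. For the second, the law of the $t$-th visit to $\Oc$ is invariant under rotations about $p$, because $\Oc$ does not depend on $\xi$. By \eqref{ocean} and \eqref{tails}, a given $t$ contributes at most
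\[\lambda e^{CR-t/(\Lambda t_0)}+Ce^{(m'+4)L/2-cR}.\]
Take $R=ct/(\Lambda t_0)$ and sum over $t$.

\emph{Conclusion.} Assume that $\Nn_m$ fails and $H(x_T)\ge0$. Let $m'\ge m$ be minimal such that at most $m'/q$ cells are queried up to time $T$. The bad points within $R_1$ of these cells are covered by fewer than $m'/\sqrt L$ balls of radius $R_1$.

A point of $\Fl(x)$ is within $2$ of $x$ or within $1$ of the center of an empty unit ball. In the second case it is within $2$ of a bad point. Hence, after enlarging their radius to $CL$, our balls cover the flowers of the legs that are not good, and the flowers of the visited vertices outside $\Oc$.

The part of the path after its last visit to $\Oc$ has connected flower, so this visit has height at least $-Cm'\sqrt L\ge-m'L$. Therefore there are fewer than $\Lambda_1m't_0$ visits to $\Oc$, and at most $(C\Lambda_1t_0+e^{CL})m'$ queries. This is much less than $m'/q$, so $m'=m$ by minimality. We have proved (b) and (d). A completed good leg that is not wild makes at least $t_0$ visits to $\Oc$. With item 3 this gives (a). Finally (c) follows from (a) and (b).
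\end{proof}

\begin{proposition}\label{cuts}
Let $Z_{m,j}$ be the total weight of the $m$-climbs from $B(p,1)$ for which at least $j$ of the levels $1,\dots,m-1$ are not cuts. Then
\[(\E Z_{m,j}^2)^{1/2}\le\exp\big(-jL+Cm\sqrt L+CL\big).\]
\end{proposition}
\begin{proof}
We may assume $j<m$. The event $\Nn_m$ contributes at most $e^{mW}\lambda^{-m/2}$, so consider a climb outside it. Call $\{|H-kW|\le10L\}$ the $k$-th window. At most $Cm/\sqrt L$ windows meet the balls of Lemma \ref{apriori}(b). Call the others clean.

Suppose that window $k$ is clean and that every leg starting within $8L$ of height $kW$ goes up. Then the path crosses this range by consecutive up legs, and afterwards stays above $kW+6L-1$. Each of these legs lasts more than $t_0$ moves and never drops $L$ below its starting height. At most nine of them meet the gap. So (i) and (ii) hold, and $k$ is a cut.

Thus a clean window that is not a cut contains a good leg which is wild or goes down. In the second case, an interval of heights of length $L$ in that window is crossed upwards at least twice. Let $N_u$ and $N_w$ count the good legs that go up and that are wild. Each good leg gains at most $L+2\ell$ in height. Counting upward crossings, and then counting the wild legs once more, gives
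\[N_u+2N_w\ge20m+j-Cm/\sqrt L-C .\]

Count $N_u$ and $N_w$ over the first $\Lambda m$ good legs of the walk. Given the past, each such leg multiplies the expectation of $e^{(L-\sqrt L)(N_u+2N_w)}$ by at most $1+\Lambda e^{-\sqrt L}$. So for every $\omega$ and every starting vertex this expectation is at most $e^m$. By Markov's inequality the displayed event has probability at most $\exp(-mW-jL+Cm\sqrt L+CL)$.
\end{proof}

\subsection{The endpoint of a bridge}

Let $b_m$ be the supremum over $p$ of the expected total weight of the $m$-bridges starting in $B(p,1)$. Define $b_m^*$ in the same way, counting only the bridges whose endpoint is sent by $A$ into a given unit cube, and taking also the supremum over cubes.

\begin{lemma}\label{mass}
For all $M\ge1$ one has $\sum_{m\le M}b_m^2\le e^{CL}M$.
\end{lemma}
\begin{proof}
Put $h_t=h(x_0,x_t)$ and, for integers $u\ge0$, $n_u=t_0^{-1}\#\{t\ge0:u\le h_t<u+1\}$. For $t\le t'$ we have $h_{t'}-h_t\ge h(x_t,x_{t'})-D(0,t,t')$. So Theorem \ref{speedthm} and \eqref{speedlower} give
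\begin{align*}
\Ph(|h_{t'}-h_t|\le1)&\le\Lambda\big(1+(t'-t)/t_0\big)^{-4},\\
\Ph(h_t\le M+1)&\le\Lambda(t/t_0)^{-4}\qquad\text{if }t\ge\Lambda Mt_0 .
\end{align*}
Use the first bound for $t<\Lambda Mt_0$, and the geometric mean of the two otherwise. Summing over $t\le t'$ gives $\sum_{u\le M}\Eh n_u^2\le\Lambda M$.

An $m$-bridge spends at least $t_0$ moves at least $s=mW-6L-3$ above its starting height. The law $\Ph$ dominates a constant multiple of the unbiased one. So Mecke's formula and \eqref{tails} give
\[b_m\le Ce^{mW}t_0^{-1}\sum_t\Ph\big(H(x_t)-H(x_0)\ge s\big)\le e^{CL}\sum_{u\ge s-1}e^{-c(u-s)}\,\Eh n_u .\]
The lemma follows by Cauchy--Schwarz.
\end{proof}

\begin{lemma}\label{slide}
One has $b_m^*\le e^{CL}(1+b_m)\,m^{-(r-1)/2}$.
\end{lemma}
\begin{proof}
By Proposition \ref{cuts}, bridges with fewer than $m/2$ cuts contribute at most $e^{CL-m}$. Fix the set of cuts $k_1<\dots<k_j$, with $j\ge m/2$. The horospheres $\{H=k_iW\}$ divide $\{0<H<mW\}$ into $j+1$ slabs, which carry independent configurations. A bridge with exactly these cuts is the same thing as a bridge without cuts in each slab, together with $j$ gaps that join them and satisfy (ii). Call a \emph{piece} the configuration in a slab together with its bridge.

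Let $S_0$ be the subgroup of $S_\xi$ that preserves $H$. It acts simply transitively on each level set of $H$ and preserves its area measure. For $1\le i\le j$, the measure $\E\sum_\gamma\lambda^{-1}P(\gamma)\delta_{\text{piece}}$ on the pieces above cut $k_i$ is $S_0$-invariant. So it factors into a measure on pieces modulo $S_0$ and the area measure for the starting point $y_i$ in its level set. By Mecke's formula the first factor has mass at most $4$, the length of the range of starting heights.

Fix the lowest piece, and fix the others modulo $S_0$. Given the position of piece $i-1$, with endpoint $y_i^-$, the point $y_i$ is distributed according to area multiplied by $\sum\lambda P(\text{gap})$. This sum is determined by the two adjacent pieces and is invariant under moving both by $S_0$. Hence the total mass $I_i$ of this distribution does not depend on the positions, and the vectors $A(y_i)-A(y_i^-)$ are conditionally independent. Each lies in a fixed translate of $\ker\rho\simeq\R^{r-1}$. By \eqref{gap}, $I_i\le e^{CL}$, and the $i$-th vector has density at most $e^{CL}/I_i$. The value of $A$ at the end of the whole bridge is the sum of these vectors plus a fixed vector.

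The choices of cuts and pieces for which half of the $I_i$ are smaller than $e^{-C_2L}$ contribute at most
\[e^{mW}\,2^m\,4^m\,e^{CLm}\,e^{-C_2Lm/4}\le e^{-m},\]
if $C_2$ is large. For the other choices, at least $m/4$ of the vectors have density at most $e^{CL}$. By \cite[Theorem 1]{BC}, a sum of $k$ independent vectors in $\R^d$ with densities at most $M$ has density at most $M(e/k)^{d/2}$. So these choices contribute at most $e^{CL}b_mm^{-(r-1)/2}$.
\end{proof}

\subsection{The second moment}

For $p,p'\in X$, consider the pairs of $m$-climbs that start within $20C_1L$ of $p$ and of $p'$, and give each pair the product of the two weights. Let $U_m(p,p')$ be the expected total weight of the pairs with at most one common cut. Let $V_m(p,p')$ be the part of it due to pairs whose flowers intersect.

\begin{lemma}\label{contact}
One has
\[U_m(p,p')\le e^{CL-mL/4},\qquad V_m(p,p')\le\exp\big(-cL^{3/2}-m-d(p,p')/\Lambda\big).\]
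\end{lemma}
\begin{proof}
Cover the starting regions by $e^{CL}$ unit balls. If there is at most one common cut, one of the climbs has at least $(m-2)/2$ levels that are not cuts. So Proposition \ref{cuts} and Cauchy--Schwarz give the first bound.

Let $m\le\sqrt L$. If neither walk is in $\Nn_m$, both climbs have at most $\Lambda t_0$ moves and only good vertices. If their flowers meet, they pass within $4\ell$ of each other. By \eqref{collide},
\[V_m\le e^{CL+2mW}\big(\lambda^{-m/2}+\Lambda t_0^2/\lambda\big)\le\lambda^{-1/3}.\]
Together with the first bound, this gives $V_m\le e^{-cL^{3/2}-2m}$ for all $m$.

We also have $V_m\le e^{CL-d(p,p')/\Lambda}$. This is clear if $d(p,p')\le\Lambda$. Otherwise one of two intersecting flowers has diameter at least $d(p,p')/3$. By Lemma \ref{apriori}(c), that walk lies in $\Nn_{m'}$ with $m'=\lfloor d(p,p')/\Lambda\rfloor$. For $m\le m'$ we get $V_m\le e^{CL+2m'W}\lambda^{-m'/2}$, and for $m>m'$ we use the bound on $U_m$. The geometric mean of the two estimates for $V_m$ proves the lemma.
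\end{proof}

\begin{proposition}\label{second}
If $Z_m$ is the total weight of the $m$-climbs from $B(o,1)$, then $\sup_M\frac1M\sum_{m\le M}\E Z_m^2<\infty$.
\end{proposition}
\begin{proof}
Let $F_m(p,p';\cdot)$ be the expected weighted distribution of the two endpoints, for pairs of $m$-bridges with disjoint flowers that start within $20C_1L$ of $p$ and $p'$. Put $F_0=\delta_{(p,p')}$ and $b_0=0$. By Lemma \ref{bk}, $F_m$ has mass at most $e^{CL}(1+b_m)^2$. For $m\ge1$ it gives mass at most $e^{CL}b_mb_m^*$ to the pairs $(y,y')$ with $A(y)-A(y')$ in a given unit cube. Since $A$ is $1$-Lipschitz and $r\ge4$, Lemmas \ref{slide} and \ref{contact} give
\[\theta_{m,m'}:=\Lambda^4\sup_{p,p'}\int V_{m'}\,dF_m(p,p';\cdot)\le e^{CL-cL^{3/2}-m'}\,\frac{(1+b_m)^2}{(1+m)^{3/2}},\]
with $\Lambda$ as in \eqref{gap}. By Lemma \ref{mass}, for large $\lambda$,
\begin{equation}\label{small}
\sum_{m\ge0,\ m'\ge1}\theta_{m,m'}\le1/2 .
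\end{equation}

Now decompose a pair of climbs counted in $Z_m^2$. Pairs without common cuts contribute at most $U_m$. Otherwise let $k$ be the first common cut. Let $k''$ be the first later common cut such that the two bridges from $k$ to $k''$ have intersecting flowers. Let $k^*$ be the common cut preceding $k''$. Let $k'$ be the one preceding $k^*$ if $k^*>k$, and let $k'=k$ otherwise.

The bridges from $k$ to $k'$, if any, have disjoint flowers. The bridges from $k'$ to $k''$ have at most one common cut, and their flowers intersect. Indeed, if $k^*>k$, the minimality of $k''$ forces the intersection to lie at height at least $k^*W-7L>k'W+7L$. Repeat the procedure from $k''$. When no $k''$ exists, the bridges up to the last common cut have disjoint flowers, and the remaining climbs have no common cut.

The parts so obtained depend on the configurations in disjoint slabs, the first and last slabs being unbounded in height. We bound the gaps between them by \eqref{gap}, after which the expectation factors. The first and last parts contribute terms $U$, which are summable in their lengths. Each round of the procedure contributes a factor $\theta$, and the last pair of bridges contributes the mass of $F$. By \eqref{small},
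\[\E Z_m^2\le\sum_{k\le m}c_k(1+b_{m-k})^2\qquad\text{with}\quad\sum_kc_k<\infty .\]
Lemma \ref{mass} concludes the proof.
\end{proof}

\subsection{From climbs to the harmonic measure}

\begin{proof}[Proof of Theorem \ref{acthm}]
We now let $\xi$ vary, and constants may depend on $\lambda$. We have
\[Z_m(\xi)=\frac{e^{mW}}{\lambda}\sum_{y\in\omega\cap B(o,1)}P_y\big(H_\xi(x_t)\ge mW-6L\text{ for some }t\big),\]
and its law does not depend on $\xi$. Put $\bar Z_M=\frac1M\sum_{m\le M}Z_m$. By Proposition \ref{second} and Fatou's lemma, $\liminf_M\|\bar Z_M\|_{L^2(\mu)}<\infty$ almost surely.

By \eqref{shadow} there is $C_3$ such that $\Sigma_x=\{\xi:H_\xi(x)\ge h(o,x)-C_3\}$ has $\mu_x$-measure at least $1/2$ for all $x$. Fix a typical path, with limit $\zeta$. Let $z_m$ be its first vertex with $h(o,z_m)\ge mW-6L+C_3$. Edge lengths along the path are stationary and integrable, and $h(o,x_t)/t\to2\rho(v)>0$. By the ergodic theorem there is $C$ such that $z_m$ is reached through an edge of length at most $C$ for a set of $m$ of lower density at least $1/2$. For these $m$,
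\[e^{mW}\one_{H_\xi(z_m)\ge mW-6L}\,d\mu(\xi)\ge e^{mW-h(o,z_m)}\one_{\Sigma_{z_m}}d\mu_{z_m}\ge c\,\one_{\Sigma_{z_m}}d\mu_{z_m},\]
and $\mu_{z_m}\to\delta_\zeta$. Average over $m$ and apply Fatou's lemma to the integral over paths. For continuous $\psi\ge0$ and $y\in\omega\cap B(o,1)$ we obtain
\[c\int\psi\,d\nu_y\le\liminf_M\int\psi\bar Z_M\,d\mu\le\|\psi\|_{L^2(\mu)}\liminf_M\|\bar Z_M\|_{L^2(\mu)} .\]
So $\nu_y$ has a density in $L^2(\mu)$, and by invariance so does every $\nu_x$.

The measures $\nu_x$ are mutually equivalent, so the set of $(\omega,\xi)$ where the density is positive is $G$-invariant. The Poisson process is mixing and the stabilizer of $\xi$ is not compact. Hence $G$ acts ergodically on pairs $(\omega,\xi)$, and this set has full measure.
\end{proof}

Our argument says nothing about small intensities.

\begin{question}
In rank at least four, is there $\lambda_c>0$ such that $\nu_x$ is singular for $\lambda<\lambda_c$ and absolutely continuous for $\lambda>\lambda_c$?
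\end{question}

\section{Application to dimension drop}\label{sec:drop}

We give $\F$ a Riemannian metric. The dimension of a measure is the infimum of the Hausdorff dimensions of its sets of full measure.

\begin{theorem}[Dimension drop in rank at most three]\label{dropthm}
If $r\le3$, then for every $\lambda>0$ there is $d_\lambda<\dim\F$ such that almost surely $\dim\nu_x=d_\lambda$ for all vertices $x$.
\end{theorem}

In this section $\lambda$ is fixed and constants may depend on it. We will show that, under $\Ph$, the configuration along the flat joining $\eta$ to $\xi$ is exponentially atypical.

\subsection{The walk biases the configuration}

A \emph{test function} of range $R$ is a bounded $G$-invariant function $\varphi(p,\eta,\xi,\omega)$ of a point of $X$, two points of $\F$ and a configuration, with the following properties. It depends on $\omega$ only through $\omega\cap B(p,R)$ and has mean zero under $\P$. It vanishes unless $\eta$ and $\xi$ are transverse and their flat meets $B(p,R)$. For $p=o$ it is uniformly Lipschitz in $(\eta,\xi)$.

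Let $\tau(p)\in\Z\cup\{\infty\}$ be the first time at which $\Fl(x_t)$ meets $B(p,R)$. With $\eta,\xi$ the limits of the walk, put
\[\beta_t=\int_{\tau(p)=t}\varphi(p,\eta,\xi,\omega)\,dp .\]
This sequence is stationary under $\Ph$, and $\vol\{p:\tau(p)=0\}$ has moments of all orders.

\begin{lemma}\label{bias}
There is a test function with $\Eh\beta_0\ne0$.
\end{lemma}

The proof compares Na\"im currents before and after inserting points. This idea is due to Sakamoto \cite{Sak}.

\begin{proof}
Let $U_R$ be the set of vertices whose flower meets $B(o,R)$. Using two-sided walks, define a measure on transverse pairs, of integrable total mass, by
\[J_R=\sum_{x\in U_R}\deg(x)\,P_x\big((\eta,\xi)\in\cdot\,,\ x_t\notin U_R\text{ for all }t<0\big).\]
By mass transport, $\Eh\beta_0$ is a positive multiple of $\E\int\varphi(o,\cdot,\cdot,\omega)\,dJ_R$. The measure $\sum_x\deg(x)P_x$ is shift invariant. So for $R_0<R$, the difference $J_R-J_{R_0}$ counts only paths that avoid $U_{R_0}$, and it depends only on $\omega\setminus B(o,R_0)$.

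Suppose the lemma is false. Let $\E_0$ denote conditional expectation given $\omega\setminus B(o,R_0)$. Let $\chi$ be smooth with compact support in the transverse pairs, and let $Y$ be a bounded local function of $\omega$. The $K$-average of $\chi\cdot(Y-\E_0Y)$ defines a test function for all large $R$. Therefore $\E[(Y-\E_0Y)J_{R_0}(\chi)]=0$. As $Y$ and $\chi$ are arbitrary, $J_{R_0}$ is almost surely a function of $\omega\setminus B(o,R_0)$, for every $R_0$.

Fix $\psi\in C(\F)$ and put $u(x)=\int\psi\,d\nu_x$. For $x\in U_{R_0}$ let
\[e(x)=\deg(x)\,E_x[\psi(\xi);\ x_t\notin U_{R_0}\text{ for all }t>0].\]
This function vanishes in $B(o,R_0)$ and is unaffected by changes of $\omega$ in that ball. By the last exit decomposition, $u$ agrees on $U_{R_0}$ with the Green potential of $e$. Hence
\begin{equation}\label{variational}
J_{R_0}(\psi\otimes\psi)=\sum e\,u=\max_f\Big(2\sum e\,f-\En(f)\Big),
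\end{equation}
where $f$ ranges over the $\En$-closure of the finitely supported functions. The maximizer is unique and equals $u$ on $U_{R_0}$.

By Sard's theorem, almost surely the following holds at the center of every empty ball: the differences of the distances to the vertices on its boundary have independent gradients. So each edge has a \emph{witness}, a point whose only nearest vertices are the two ends of the edge.

Let $y\in B(o,R_0/2)$ be a vertex and $y'$ a neighbor. Choose a regular simplex $e_0,\dots,e_n$ of unit vectors at $y$ such that $e_0+e_1$ points to a witness of $yy'$. Form $\omega_1$ by replacing $y$ with the points $y_i=\exp_y(\varepsilon e_i)$, and form $\omega_2$ by putting $y$ back. We have $d(p,y_i)=d(p,y)-\varepsilon\langle e_p,e_i\rangle+O(\varepsilon^2)$, where $e_p$ is the direction from $y$ to $p$. For small $\varepsilon$ this has two consequences.
\begin{itemize}
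\item Identifying the $y_i$ in the graph of $\omega_1$ gives a multigraph that contains the graph of $\omega$, with $yy'$ at least doubled. Indeed, witnesses persist under small perturbations, and the directions of the witnesses of $yy'$ fill a neighborhood of the direction of $e_0+e_1$. So $y'$ is adjacent to both $y_0$ and $y_1$.
\item The graph of $\omega_2$ contains that of $\omega_1$ and all the edges $yy_i$. Indeed, the cell of $y$ has diameter $O(\varepsilon)$, and a Euclidean regular simplex together with its center has a complete Delaunay graph, in which each edge has a witness.
\end{itemize}
Both properties are stable under small displacements of the new points. So by Mecke's formula we may assume that \eqref{variational} has the same value for $\omega$, $\omega_1$ and $\omega_2$. Equality for $\omega_1$ and $\omega_2$ forces the maximizer for $\omega_1$ to be constant on the $y_i$. Equality for $\omega$ and $\omega_1$ then forces it to be the maximizer for $\omega$, and to take the same value at $y$ and $y'$.

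Thus $u$ is constant for every $\psi$. Since $u(x_t)\to\psi(\xi)$, all the $\nu_x$ equal a single Dirac mass. The law of its atom is a $G$-invariant probability on $\F$, which is impossible.
\end{proof}

\subsection{A quadratic statistic}

Fix $\varphi$ as in Lemma \ref{bias}, and let $\bar\beta=\Eh\beta_0$. Decompose $u\in\mathfrak a$ as $u=u^\parallel v+u^\perp$, with $u^\parallel\in\R$ and $u^\perp\perp v$. Given $M$ and a large integer $T$, we follow \cite{Lac} and put
\begin{gather*}
Q=\{0\le u^\parallel\le T/10,\ |u^\perp|\le M\sqrt T\},\\
g(u)=\frac1{u^\parallel}\,\one\big\{\sqrt T\le u^\parallel\le T/10,\ |u^\perp|\le M\sqrt{u^\parallel}\big\}.
\end{gather*}
For $z\in\mathfrak a$ define a bounded function of $(\eta,\xi,\omega)$ by
\[\Theta(z)=\frac{c_0}{T\sqrt{\log T}}\iint\one_Q\big(A_\xi(p)-z\big)\,g\big(A_\xi(p')-A_\xi(p)\big)\,\varphi(p)\varphi(p')\,dp\,dp' .\]

\begin{lemma}\label{null}
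If $r\le3$, one can choose $c_0>0$, depending on $M$ but not on $T$, so that $\E e^{\Theta(z)}\le2$ for all fixed $\eta,\xi,z$.
\end{lemma}
\begin{proof}
Integrating $\varphi$ over the fibers of $A_\xi$ gives a bounded centered field $\Phi$ on $\mathfrak a$. Its restrictions to sets more than $2R$ apart are independent. The double integral is a constant times an average, over $u_0,u_1\in[-3R,3R]^r$, of the sums
\[\sum_{k,k'\in6R\Z^r}\one_Q(u_0+k-z)\,g(u_1+k'-k)\,\Phi(u_0+k)\,\Phi(u_0+u_1+k') .\]
The pairs $(\Phi(u_0+k),\Phi(u_0+u_1+k))$ are independent for distinct $k$, and the diagonal coefficients vanish. The sum of the squares of the coefficients is at most
\[C_M\,T^{(r+1)/2}\sum_{t\le T}t^{(r-1)/2-2}\le C_M\,T^2\log T .\]
Decoupling and the Hanson--Wright inequality \cite{RV} show that such a sum, divided by a large multiple of the $\ell^2$ norm of its coefficients, has exponential moment at most $2$. Jensen's inequality takes care of the average.
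\end{proof}

Put $\sigma_t=A_\xi(x_t)$, a sequence with stationary increments. Let $\Psi_i$ be the indicator that $(\sigma_{jT}-\sigma_{iT})^\parallel\ge T/2$ for all $j>i$. By Theorem \ref{speedthm}, $\Ph(\Psi_0=1)\to1$ as $T\to\infty$.

\begin{lemma}\label{signal}
If $M$ is large, then $\Eh[\Psi_0\Theta(z)]\to\infty$ as $T\to\infty$, uniformly for $|z|\le\sqrt{rT}$.
\end{lemma}
\begin{proof}
Only pairs with $d(p,p')>2R$ contribute. On $\{\tau(p)=\infty\}$ the law of the path is unaffected by the configuration in $B(p,R)$, and $\varphi(p)$ has mean zero. So we may restrict the integral to $\tau(p)<\infty$ without changing the expectation, and then likewise to $\tau(p')<\infty$. Split it according to $\tau(p)=i$ and $\tau(p')=j$.

By Theorem \ref{speedthm}, outside an event of probability $O(T^{-10})$ we have, for all $i,j$ and all $p$ with $\tau(p)=i$,
\[|A_\xi(p)-\sigma_i|\le(T+|i|)^{0.1},\qquad|\sigma_j-\sigma_i-(j-i)v|\le(T+|i|)^{0.1}+|j-i|^{0.6}.\]
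The double integral is always $O(T^3)$, so that event is negligible. Up to an error $o(T\log T)$ in the expected integral, we may therefore sum over $0\le i\le T/10$ and $\sqrt T\le j-i\le T/10$, and treat the constraints on parallel components as satisfied. For each such $(i,j)$, the kernel equals $(1+o(1))/(j-i)$ unless a perpendicular constraint fails. By Chebyshev's inequality this has probability $O(M^{-2})$. Hence Cauchy--Schwarz gives, for the expectation of $\Psi_0$ times the double integral,
\[\sum_{i,j}\frac{\Eh[\beta_i\beta_j]+O(1/M)+o(1)}{j-i}+o(T\log T).\]
By ergodicity $\Eh[\beta_0\beta_t]\to\bar\beta^2$ in the Ces\`aro sense. So this equals $(\bar\beta^2+O(1/M)+o(1))\,T\log T/20$. For large $M$ we get $\Eh[\Psi_0\Theta(z)]\ge c\sqrt{\log T}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dropthm}]
Let $z_0$ be uniform in the centered cube of side $\sqrt T$ and independent of everything else. Let $z_i$ be the point of $z_0+iTv+\sqrt T\,\Z^r$ nearest to $\sigma_{iT}$, and write $z_{i+1}-z_i=Tv+\sqrt T\,k_i$. By Theorem \ref{speedthm}, $\Eh|k_0|$ is bounded uniformly in $T$. Fix $C_4$ with $4\sum_{k\in\Z^r}e^{-C_4(1+|k|)}\le e^{-1}$. The sequence
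\[Y_i=\Psi_i\Theta(z_i)-C_4(1+|k_i|)\]
is stationary. By Lemma \ref{signal} we may fix $T$ so that it has positive mean. Then $\sum_{i<N}Y_i\to\infty$ with positive probability.

Given $\omega$ and $z_0$, let $E_N$ be the set of transverse pairs $(\eta,\xi)$ for which there exist $k_0,\dots,k_{N-1}\in\Z^r$ and $I\subset\{0,\dots,N-1\}$ with the following property. The points $z_i$ built from the $k_i$ have parallel components at least $T/3$ apart for $i\in I$, and
\[\sum_{i\in I}\Theta(z_i)\ge C_4\sum_{i<N}(1+|k_i|).\]
For fixed $\eta,\xi,(k_i),I$, the terms on the left are independent under $\P$. Adding the point $o$ changes at most one of them, by a bounded amount. So Lemma \ref{null} and a union bound show that a fixed pair lies in $E_N$ with probability at most $Ce^{-N}$, for the unbiased law of $\omega\cup\{o\}$. Hence almost surely $\mu\otimes\mu(E_N)\le e^{-N/2}$ for all large $N$.

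Suppose $\sum_{i<N}Y_i\to\infty$. Since $\Theta$ is bounded, $\sum_{i<N}|k_i|\le CN$ for large $N$. The points $p$ involved in these $Y_i$ then lie in $B(o,CN)$. There $\varphi(p)$ and $A_\xi(p)$ are $e^{CN}$-Lipschitz in $(\eta,\xi)$. So for a large constant $C_5$, moving $(\eta,\xi)$ by $e^{-C_5N}$ changes $\sum_{i<N}\Psi_i\Theta(z_i)$ by at most $1$, the $\Psi_i$ and $z_i$ being kept fixed.

Thus, with positive probability, $(\eta,\xi)$ belongs to the set $E$ of pairs whose $e^{-C_5N}$-neighborhood lies in $E_N$ for all large $N$. This set depends only on $\omega$ and $z_0$. Counting disjoint balls in $E_N$ shows that $\dim E\le2\dim\F-1/(2C_5)$.

The lower local dimension of $\nu_o$ at $\xi$ is shift invariant, because $G$ acts on $\F$ by diffeomorphisms and the harmonic measures of neighbors are comparable. By ergodicity it is a constant $d_\lambda$, and then $\dim\nu_o=d_\lambda$. The measure $\nu_o\otimes\nu_o$ has lower local dimension at least $2d_\lambda$ almost everywhere, and it charges $E$ with positive probability. Therefore $2d_\lambda\le2\dim\F-1/(2C_5)$.
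\end{proof}

\section{Proof of the estimate for the vector speed}\label{sec:speed}

We prove Theorem \ref{speedthm} in both of its regimes at once. The exponent $\kappa$ is arbitrarily large, and $C$ and $\Lambda$ may depend on it. Put $\delta=\min(1,\lambda^{-1/n})$, so that $t_0\le\delta^{-2}\le\Lambda t_0$.

A Voronoi cell that meets $B(o,\delta)$ and leaves $B(o,Cs)$, for $s\ge\delta$, forces an empty ball of radius $s$ in $B(o,Cs)$. This has probability at most $C(s/\delta)^ne^{Cs}e^{-\lambda\vol B(o,s/2)}$. Hence the following have moments of all orders, bounded uniformly for $\lambda\ge1$ (compare \cite{Paq}): the number of cells meeting $B(o,\delta)$, their degrees, and $\lambda$ times the volume of the $\delta$-neighborhood of their flowers.

\subsection{Decay of correlations}

Consider $G$-equivariant functions $F(\omega,x)$ of a configuration and one of its vertices. Their values lie either in $L^2(X)$, or in $\R$, in which case we assume $\Eh F=0$. By mass transport, $P$ is self-adjoint on these functions, and it contracts each norm $\|\cdot\|_\kappa$.

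\begin{lemma}\label{decay}
One has $\|P^tF\|_2\le\Lambda\,(t/t_0)^{-\kappa}\|F\|_4$.
\end{lemma}
\begin{proof}
Let $\mathcal D(F)=\langle F,(1-P)F\rangle$. We first show that, for $1<s<2$,
\begin{equation}\label{poincare}
\|F\|_s\le C_s\,\delta^{-1}\mathcal D(F)^{1/2}.
\end{equation}
Let $\tilde F(p)$ be the value of $F$ at the vertex nearest to $p$. Let $\Delta(p)$ be the sum of $|dF|$ over the oriented edges between cells that meet $B(p,\delta)$. Give each such edge a weight equal to $\lambda$ times the volume of the $\delta$-neighborhood of its first cell. By mass transport, the sum of $|dF|^2/\text{weight}$ has mean at most $C\mathcal D(F)$. The sum of the weights has bounded moments. So Cauchy--Schwarz and H\"older give $\|\Delta(o)\|_{L^s(\P)}\le C\mathcal D(F)^{1/2}$. Cutting a geodesic into steps of length $\delta$, we get
\[\|\tilde F(p)-\tilde F(o)\|_{L^s(\P)}\le C\delta^{-1}\mathcal D(F)^{1/2}\qquad\text{for }p\in B(o,1).\]

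The representations of $G$ on $L^2(\P)\otimes L^2(X)$ and on $L^2_0(\P)$ are contained in multiples of the regular representation, the second by the chaos decomposition. As $G$ is not amenable, averaging over $\{g:d(o,go)\le1\}$ has norm less than $1$ on both. It is a contraction in $L^1$. By interpolation, one of its powers has norm at most $1/2$ in $L^s$, modulo constants in the real case. Since $g$ sends $\tilde F(o)$ to $\tilde F(go)$, we obtain $\|\tilde F(o)-F_0\|_{L^s(\P)}\le C\delta^{-1}\mathcal D(F)^{1/2}$. Here $F_0$ is a constant, which is zero in the vector case.

For vertices $x\in B(o,\delta)$ we have $|F(x)-F_0|\le|\tilde F(o)-F_0|+\Delta(o)$. Mecke's formula and H\"older's inequality now bound $\|F-F_0\|_{s'}$ for every $s'<s$. Since $s$ is arbitrary, and $\Eh F=0$ in the real case, \eqref{poincare} follows.

We conclude as in \cite{Lig}. Let $\|F\|_4=1$ and $u_t=\|P^tF\|_2^2$. By H\"older, $\|P^tF\|_2\le\|P^tF\|_s^\theta$, where $\theta\to1$ as $s\to2$. By laziness and \eqref{poincare},
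\[u_t-u_{t+1}\ge\mathcal D(P^tF)\ge c\,\delta^2u_t^{1/\theta}.\]
Hence $u_t\le C(\delta^2t)^{-\theta/(1-\theta)}$.
\end{proof}

The real case shows that the walk with its configuration, modulo $G$, is strongly mixing with coefficients at most $\Lambda(t/t_0)^{-\kappa}$. In particular the shift is ergodic.

For the vector case, let $F(\omega,x)$ be the $P_x$-expectation of the indicator of the $1$-neighborhood of $\Fl(x_0,\dots,x_{t_0})$. The volume and the diameter of this neighborhood have bounded moments. At high intensity this follows from Lemma \ref{local}(a): the neighborhood lies in $B(x_0,2)$ except with probability $Cq$, and it is always a union of $t_0+1$ sets whose sizes have bounded moments. The flowers of two blocks of $t_0$ moves, a time $t$ apart, meet with probability at most $C\langle F,P^tF\rangle$. Summing over pairs of blocks,
\begin{equation}\label{separate}
\Ph\big(\Fl(x_t)\cap\Fl(x_{t'})\ne\emptyset\text{ for some }t\le0,\ t'\ge kt_0\big)\le\Lambda k^{-\kappa}.
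\end{equation}

\subsection{Almost additivity}

Let $i\le0\le j$ and $k\ge1$, and put $y=x_{kt_0}$. Except with probability $\Lambda k^{-\kappa}$, the event in \eqref{separate} fails and $x_0,\dots,x_{kt_0}$ lie in $B(o,k^2)$. If $j\le kt_0$, then $D(i,0,j)\le2k^2$.

Otherwise apply Lemma \ref{bk} to the paths $(x_0,x_{-1},\dots,x_i)$ and $(y,\dots,x_j)$, bounding by $1$ the probability of going from $o$ to $y$. Their joint law is dominated by a product measure of mass at most $C\lambda e^{Ck^2}$, under which the second path is rotation invariant about $y$. By \eqref{rot},
\[\Ph\big(D(i,0,j)>u+2k^2\big)\le\Lambda k^{-\kappa}+C\lambda e^{Ck^2-cu}.\]
Taking $u=C(k^2+\log(2+\lambda))$ proves $\|D\|_\kappa\le\Lambda$.

We now use the dyadic decomposition of \cite{MS}. For $t=2^mt_0$, the vector $a(x_0,x_t)$ is the sum of the $2^m$ vectors $a(x_{it_0},x_{(i+1)t_0})$, minus $2^{m-l}$ defects of additivity for each $1\le l\le m$. The defects at level $l$ are functions of consecutive blocks of $2^lt_0$ moves.

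By \cite{Yok}, a sum of $N$ terms of a centered stationary sequence with unit $L^{2\kappa}$ norm has $L^\kappa$ norm at most $C\sqrt N$, provided the strong mixing coefficients are bounded by a sufficiently high negative power of the lag. We apply this at each level, after splitting the sum into $\Lambda$ arithmetic progressions. Summing over the levels gives
\[\|a(x_0,x_t)-\Eh a(x_0,x_t)\|_\kappa\le\Lambda2^{m/2}.\]
Also $|\Eh a(x_0,x_{2t})-2\Eh a(x_0,x_t)|\le\Lambda$. So there is $v$ in the closed chamber with
\begin{equation}\label{mean}
|\Eh a(x_0,x_t)-tv|\le\Lambda\qquad\text{for }t=2^mt_0 .
\end{equation}
Binary expansion and the bound on $D$ extend the estimate for $\|a(x_0,x_t)-tv\|_\kappa$ to all $t$.

\subsection{Regularity and convergence}

By \eqref{mean}, to prove that $\alpha(v)>0$ for a simple root $\alpha$ it suffices to show that $\alpha(a(x_0,x_t))\to\infty$ in probability. We adapt Furstenberg's martingale argument.

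The equivariant maps from pairs $(\omega,x)$ to probabilities on $\F$ form a weak-$*$ compact convex set, on which $P$ acts continuously. Let $x\mapsto\pi_x$ be a fixed point. Write $\pi(\omega,p)$ for its value at the vertex nearest to $p$. By rotation invariance $\E\pi(\omega,p)=\mu_p$. So $\pi(\omega,p)\to\delta_\zeta$ in probability as $p$ tends to $\zeta\in\F$ along a regular ray.

Choose $g_t\in G$ uniformly among the elements that send $o$ into the Voronoi cell of $x_t$. The law of $\omega_t=g_t^{-1}\omega$ does not depend on $t$ and is absolutely continuous with respect to $\P$. The martingale $\pi_{x_t}$ converges almost surely. For fixed $p$, the graph distance from $x_t$ to the vertex nearest to $g_tp$ is tight, and so is the inverse of the probability of walking directly there. It follows that, for fixed $p$ and $p'$,
\begin{equation}\label{merge}
g_t\,\pi(\omega_t,p)-g_t\,\pi(\omega_t,p')\to0\quad\text{weakly, in probability.}
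\end{equation}

Choose $\zeta_1,\dots,\zeta_k\in\F$ whose unit highest weight vectors $e_i$ span the Tits representation of $\alpha$. If $\alpha(a(o,go))\le M$, then $\|ge_i\wedge ge_j\|\ge ce^{-M}\|g\|^2$ for some $i,j$. So there is $\varepsilon=\varepsilon(M)$ such that $g$ sends the $\varepsilon$-balls about $\zeta_i$ and $\zeta_j$ to sets at least $\varepsilon$ apart. Choose points $p_i$ such that, with probability as close to $1$ as we wish, each $\pi(\omega_t,p_i)$ gives mass at least $0.9$ to the $\varepsilon$-ball about $\zeta_i$. Then \eqref{merge} shows that $\Ph(\alpha(a(o,g_to))\le M)\to0$. Thus $v$ lies in the open chamber.

By Borel--Cantelli, almost surely $a(o,x_t)/t\to v$ and $d(x_t,x_{t+1})=o(t)$. By Kaimanovich's criterion \cite{Kai}, such a sequence stays within $o(t)$ of a geodesic ray of type $v$. So it converges to some $\xi\in\F$, and likewise $x_{-t}$ converges to some $\eta$. If $\eta$ and $\xi$ were not transverse, then $D(-t,0,t)$ would tend to infinity. By Fatou's lemma this has probability zero. Finally,
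\[A_\xi(x_t)=\lim_{u\to\infty}\big(a(o,x_u)-a(x_t,x_u)\big),\]
so Fatou's lemma gives $\|A_\xi(x_t)-a(x_0,x_t)\|_\kappa\le\Lambda$. This completes the proof of Theorem \ref{speedthm}.\qed

\appendix

\section{The walk in a regular region}

\begin{proof}[Proof of Lemma \ref{local}]
Extend $f$ to $X$ as a constant on each Voronoi cell. Let $\bar f$ be its average against a smooth radial kernel of radius $\ell$. In a regular region, the cells meeting $B(p,\ell)$ form a connected graph with at most $\Lambda$ edges. Let $\Delta(p)$ be the sum of $|df|$ over these edges. Then $\ell|\nabla\bar f(p)|\le C\Delta(p)$, and $|f(x)-\bar f(p)|\le\Delta(p)$ for vertices $x\in B(p,\ell)$.

Let $B$ be a ball whose $10\ell$-neighborhood is regular, let $\En_B$ be the energy of the edges in that neighborhood, and let $B'$ be the $\ell$-neighborhood of $B$. For $s\ge2$ and any constant $f_0$ we get
\begin{gather*}
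\int_{B'}|\nabla\bar f|^2\le\Lambda\ell^{n-2}\En_B(f),\\
\|f-f_0\|_{\ell^s(\omega\cap B)}\le\Lambda\ell^{-n/s}\|\bar f-f_0\|_{L^s(B')}+\Lambda\En_B(f)^{1/2}.
\end{gather*}

Let $f_z$ be the mean of $\bar f$ on $B(z,3)$. The Poincar\'e inequality on $B(z,7)$ gives (c).

If $f$ is supported in $B(y,R)$, the spectral gap of $X$ gives $\sum\deg(x)f(x)^2\le\Lambda t_0\En(f)$. So the walk stays in this ball for $t$ moves with probability at most $\lambda e^{-t/(\Lambda t_0)}$, which proves (b).

If $f$ is supported in $B(y,1)$, the Sobolev inequality of $X$ \cite{HS} gives $\|f\|_{2n/(n-2)}^2\le\Lambda\En(f)$. By Varopoulos' theorem (see \cite[Section 14]{Woe}), the walk killed outside this ball has $t$-step transition probabilities at most $\Lambda t^{-n/2}$. For $t=t_0$ this is at most $\Lambda/\lambda$.

Finally, leaving $B(y,1/2)$ requires reaching graph distance $1/(4\ell)$ from $y$. We sum the Varopoulos--Carne bound \cite[Section 14]{Woe} over exit times and exit vertices. The probability of leaving within $t_0$ moves is at most
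\[\lambda^C\exp\big(-1/(32\ell^2t_0)\big)\le q ,\]
which proves (a).
\end{proof}

\end{document}
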